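\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Left}{Left}
\DeclareMathOperator{\Right}{Right}
\DeclareMathOperator{\Near}{Near}
\DeclareMathOperator{\Far}{Far}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Inf}{Inf}

\title{A Continuous Depinning Transition for the Planar\\ Random-Field Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a domain wall driven through the zero-temperature random-field Ising model on $\Z^2$ depins continuously at every disorder strength: the fraction of spins that it flips vanishes at the critical field, as predicted by Drossel and Dahmen in 1998. The transition is also sharp and independent of the orientation of the wall. Below the critical field the wall is pinned with exponential tails. Above it, the wall has a deterministic positive speed in every direction. The main tools are a gluing inequality for the directed paths that block the dynamics and a martingale estimate for arrival times.
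\end{abstract}

\section{Introduction}

Front propagation in the zero-temperature random-field Ising model is a standard description of domain walls in disordered magnets and of fluid invasion in porous media \cite{jr91,jr92,dd,cr}. The model is defined as follows. Attach i.i.d.\ fields $h_x$ to the sites of $\Z^2$. We assume that they have a continuous and strictly positive density $\varphi$, the usual choice being a Gaussian of any variance. Fix an external field $H\in\R$ and a set $A=A_0$ of spins held at plus. A minus spin flips when it touches the plus phase and flipping lowers the energy. That is, if $N_t(x)$ is the number of neighbors of $x$ in $A_t$,
\begin{equation}
\label{eq:update}
A_{t+1}=A_t\cup\{x: N_t(x)\ge 1,\ 2N_t(x)-4+h_x+H>0\}.
\end{equation}
Sites of $A_\infty=\bigcup_t A_t$ are called \emph{invaded}. The flat front with unit normal $u$ starts from $A=\{x: x\cdot u\le 0\}$, and $\sigma_u(x)\in[0,\infty]$ denotes the time at which it invades $x$.

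Comparison with site percolation shows that the front stops when $H$ is very negative and runs forever when $H$ is large. What is known about the transition in between comes from simulations and scaling arguments. For strong disorder, the front advances like a percolation cluster, and the fraction $m(H)$ of spins that it flips appears to vanish at the critical field. For weaker disorder in three dimensions it advances coherently, and $m$ jumps \cite{jr92,cr}. The planar simulations of Ji and Robbins \cite{jr91} could not exclude such a regime. Drossel and Dahmen \cite{dd} argued that it does not exist: for Gaussian fields on $\Z^2$, they predicted that $m$ is continuous however weak the disorder is. To our knowledge this has remained open.

There are rigorous results for related models. For interfaces described by a height function, pinning at small force and positive speed at large force are proved in \cite{dds,ds}. Bodineau and Teixeira \cite{bt} ask whether such an interface can be unpinned and yet have speed zero on an interval of forces. They give a finite-size criterion for a positive lower speed, and verify it up to the threshold for a planar Lipschitz model. Ding, Yang and Zhuang \cite{dyz} study the hysteresis dynamics, in which the condition $N_t(x)\ge1$ is dropped from \eqref{eq:update}. There the plus phase nucleates everywhere and has positive density at every $H$, so there is no depinning threshold.

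We prove the prediction of Drossel and Dahmen, and we answer the question of Bodineau and Teixeira for the model \eqref{eq:update}.

\begin{theorem}
\label{thm:main}
There are a critical field $H_c\in\R$ and a continuous function $m:\R\to[0,1]$ such that, for every $H$ and every unit vector $u$,
\begin{equation}
\label{eq:m}
\Prob(\sigma_u(x)<\infty)\to m(H)\qquad\text{as } x\cdot u\to\infty .
\end{equation}
They have the following properties.
\begin{enumerate}
\item[(a)] $m(H)>0$ if and only if $H>H_c$. In particular, $m(H_c)=0$. Likewise, a nonempty finite set $A$ has $\Prob(|A_\infty|=\infty)>0$ if and only if $H>H_c$.
\item[(b)] If $H<H_c$, there is $c>0$ such that $\Prob(x\in A_\infty)\le e^{-c\,\dist(x,A)}$ for all $A$ and $x$.
\item[(c)] If $H>H_c$, each direction $u$ has a deterministic speed $v(u)\in(0,1]$. For every $p\ge1$ there is $C<\infty$, independent of $u$, such that whenever $n=x\cdot u\ge2$,
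\begin{equation}
\label{eq:speed}
\Prob\left(\sigma_u(x)<\infty,\ \Big|\sigma_u(x)-\frac{n}{v(u)}\Big|>C\sqrt n\log^3n\right)\le Cn^{-p}.
\end{equation}
\end{enumerate}
\end{theorem}

Drossel and Dahmen also predict percolation critical exponents. We do not address these, nor the behavior of $v(u)$ as $H\downarrow H_c$.

The usual route to continuity in the plane is Russo--Seymour--Welsh theory \cite{russo,sw,kst}, which builds long paths by joining short ones. Here the front is stopped by the \emph{pinning paths} of \cite{dd}, which we call barriers, and these cannot simply be joined. A barrier is directed and resists only an invasion coming from its left. It may turn left anywhere, but it may turn right only at a site with an unfavorable field. Lowering $H$ slightly would repair the right turns, but it would give no information at $H_c$.

Instead, we condition on the leftmost barrier crossing a rectangle. The layer of sites along its right side is then still random, and two hard sites in this layer suffice for a right turn. This yields a gluing inequality at a fixed value of $H$, for barriers crossing a common rectangle. If $m(H)>0$, large clockwise barrier circuits are rare. Gluing shows that slanted crossings and long-way crossings of rectangles are then rare as well. A barrier which avoids both must double back many times at every scale, and so it would be too long to fit in the lattice. This last idea is due to Bollob\'as and Riordan \cite{br}, who used it for Voronoi percolation. The conclusion is that $m(H)>0$ is equivalent to a finite-size condition, which is open in $H$.

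The speed requires a separate argument, because arrival times from a half-plane are not subadditive. We show that they concentrate using the remaining-time martingale of Aldous \cite{aldous}, which Sudijono \cite{sudijono} has applied to ballistic deposition. Martingale bounds of this kind go back to Kesten \cite{kesten}. Concentration lets us compare the front with half-planes on both sides, a scheme used by Gravner and Griffeath \cite{gg} and by Armstrong and Cardaliaguet \cite{ac}. Part (b) follows the decision-tree method of Duminil-Copin, Raoufi and Tassion \cite{drt}.

\section{Preliminaries}

Distances and diameters are taken in the $\ell^\infty$ norm $|\cdot|$. We write $B_n=\{x\in\Z^2:|x|\le n\}$ and $A^{+s}=A+B_s$. Connectedness of sets of sites refers to nearest neighbors.

The \emph{threshold} $k(x)$ is the least $j\in\{1,2,3,4\}$ with $h_x+H>4-2j$, or $5$ if there is none. A site is invaded once it has $k(x)$ invaded neighbors, so $A_t$ is increasing in $A$ and decreasing in $k$. The thresholds are i.i.d.\ and take all five values with positive probability. Put $\delta=\Prob(k(0)=5)$.

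A set $S$ is \emph{stable} if every $x\in S$ has fewer than $k(x)$ neighbors outside $S$. A stable set disjoint from $A$ is never invaded, and the complement of $A_\infty$ is stable. Let $\theta_n(H)$ be the probability that $0$ is invaded from $\{x:|x|\ge n\}$, so that $\theta_0=1$. These numbers decrease to
\[
\theta(H)=\Prob(0\text{ belongs to no finite stable set}).
\]
We will see that $m=\theta$. Define $H_c=\inf\{H:\theta(H)>0\}$. We have $\theta=0$ if the sites with $k\le4$ do not percolate, and $\theta>0$ if the sites with $k=1$ do. Hence $H_c$ is finite.

\begin{proposition}[Pinning]
\label{prop:pinning}
If $H<H_c$, there is $c>0$ with $\theta_n(H)\le e^{-cn}$ for all $n\geq 0$.
\end{proposition}
\begin{proof}
Fix $n\ge1$, let $E$ be the event defining $\theta_n$, and let $\Inf_x$ be the probability that resampling $k(x)$ changes $\mathbf 1_E$. The OSSS inequality \cite{osss} states that $\theta_n(1-\theta_n)\le\sum_x d_x\Inf_x$ for any decision tree determining $E$, where $d_x$ is the probability that the tree queries $x$.

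For $1\le j\le n$, run the dynamics from $\{y:|y|\ge j\}$, querying a site of $B_{j-1}$ when it acquires an invaded neighbor. If $0$ is not invaded, then $E$ fails by monotonicity. Otherwise, query all of $B_{n-1}$. This tree has $d_x\le\theta_j+4\theta_{j-|x|-1}\mathbf 1_{|x|<j}$. Averaging over $j$ and using $1-\theta_n\ge\delta$,
\[
\delta\,\theta_n\le\frac5n\Big(\sum_{i=0}^{n-1}\theta_i\Big)\sum_x\Inf_x .
\]
On a compact interval of fields, Russo's formula gives
\[
\theta_n'=\sum_x\sum_{j=1}^4\varphi(4-2j-H)\,\Prob(E\text{ holds if }k(x)=j\text{ but not if }k(x)=j+1)\ge c\sum_x\Inf_x.
\]
So for a suitable constant $c'>0$, the functions $f_n=\theta_n/c'$ satisfy $f_n'\ge nf_n/\sum_{i<n}f_i$. By \cite[Lemma 3.1]{drt}, a convergent, uniformly bounded sequence of increasing differentiable functions obeying this inequality has a threshold below which $f_n$ decays exponentially and above which $\lim f_n>0$. On an interval around $H_c$, this threshold must be $H_c$. Small $n$ are covered by $\theta_n\le1-\delta$.
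\end{proof}

To describe the boundaries of stable sets, draw the site $x$ as the square $x+[0,1]^2$. The corners and sides of these squares will be called \emph{vertices} and \emph{edges}. Paths and circuits run along edges, and are directed and self-avoiding. Each directed edge has a \emph{right-hand site}. A site $x$ is a \emph{defect} of a set of directed edges if it is the right-hand site of at least $k(x)$ of them. A site with threshold $5$ is never a defect. A \emph{barrier} is a path or circuit without defects.

Deleting edges, and in particular erasing loops, creates no defects. The law of the barriers is invariant under translations, under quarter turns, and under lattice reflections followed by a reversal of direction. The existence of a barrier of any prescribed kind is increasing in $k$, so such events are positively correlated by the Harris inequality.

Rectangles are axis-parallel, with integer corners and sides of length at least $2$. A \emph{chord} of a rectangle $D$ is a path in $D$ which meets $\partial D$ exactly at its two endpoints. A chord $\gamma$ from $a$ to $b$ splits the sites of $D$ into connected sets $\Left(\gamma)$ and $\Right(\gamma)$. Stretches of $\partial D$ are always read counterclockwise, so the sites along the stretch from $a$ to $b$ lie in $\Right(\gamma)$. The chord is a barrier exactly when each $x\in\Right(\gamma)$ has fewer than $k(x)$ neighbors in $\Left(\gamma)$.

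We use the duality between minimal cuts and cycles in a planar graph in the following form.
\begin{quote}
(D) Let $V$ be a nonempty connected set of sites of $D$, and let $S$ be a component of $D\setminus V$. Then the edges between $S$ and $V$ form either a chord or a circuit in the interior of $D$. They form a chord if both $S$ and $V$ contain a site along $\partial D$.
\end{quote}
In particular, the outer boundary of a finite connected set is a circuit. It is a clockwise barrier if the set is stable, and a counterclockwise barrier if its complement is stable.

\section{Barriers and Crossing Estimates}

An \emph{arc} is a set of consecutive vertices of $\partial D$. For disjoint arcs $I$ and $J$, let $I\to J$ be the event that a barrier chord of $D$ runs from $I$ to $J$. The first lemma says that left turns cost nothing.

\begin{lemma}[Envelopes]
\label{lem:envelope}
Let $\Gamma$ be a nonempty family of barrier chords of $D$. Let $X\subset\bigcap_{\gamma\in\Gamma}\Left(\gamma)$ and $Y\subset\bigcup_{\gamma\in\Gamma}\Right(\gamma)$ be connected sets, each containing a site along $\partial D$. Then some barrier chord has $X$ on its left and $Y$ on its right.
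\end{lemma}
\begin{proof}
Let $V$ be the component of $\bigcap_\gamma\Left(\gamma)$ containing $X$, and let $S$ be the component of $D\setminus V$ containing $Y$. By (D), the edges between them form a chord, which we orient with $S$ on its right. A site $x\in S$ adjacent to $V$ lies in $\Right(\gamma)$ for some $\gamma\in\Gamma$. Its neighbors in $V$ lie in $\Left(\gamma)$, so there are fewer than $k(x)$ of them.
\end{proof}

\begin{lemma}[The leftmost chord]
\label{lem:leftmost}
On the event $I\to J$, there is a barrier chord $\alpha^*$ from $I$ to $J$ whose right side contains the right side of every other. Conditionally on $\alpha^*=\alpha$, the thresholds in $\Right(\alpha)$ are independent, and each equals $5$ with probability at least $\delta$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:envelope} to all barrier chords from $I$ to $J$. Take for $X$ the sites along the stretch from $J$ to $I$, and take $Y=\bigcup_\gamma\Right(\gamma)$. The latter is connected, because each right side contains the sites along the stretch from $I$ to $J$. This gives $\alpha^*$.

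Suppose $\alpha$ is a barrier and $\alpha'$ is a chord with $\Right(\alpha')\supset\Right(\alpha)$. Then $\alpha'$ has no defect in $\Right(\alpha)$. So $\{\alpha^*=\alpha\}$ is the intersection of two events. One is that every chord $\alpha'$ from $I$ to $J$ with $\Right(\alpha')\supsetneq\Right(\alpha)$ has a defect in $\Left(\alpha)$, and it depends only on the thresholds in $\Left(\alpha)$. The other is that $\alpha$ is a barrier, which puts a separate lower bound on each threshold in $\Right(\alpha)$.
\end{proof}

For a chord $\alpha$, let $\Near(\alpha)$ consist of the sites of $\Right(\alpha)$ whose squares meet $\alpha$, and let $\Far(\alpha)$ be the rest of $\Right(\alpha)$. We need two local observations.
\begin{enumerate}
\item[(L1)] Suppose that two consecutive edges of a chord have right-hand sites $x\notin\Far(\alpha)$ and $x'\in\Far(\alpha)$, in either order. Then $x\in\Near(\alpha)$.
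\item[(L2)] Let $y\notin\partial D$ be a corner of a site $x\in\Near(\alpha)$. There is a path from $\alpha$ to $y$, along the sides of $x$ and avoiding $\partial D$, which is either trivial or has a single right-hand site, lying in $\Near(\alpha)$. There is also such a path from $y$ to $\alpha$. We call these paths \emph{links}.
\end{enumerate}
For (L1), the common vertex is a corner of $x'$, so it is not on $\alpha$ and all four sites around it lie in $\Right(\alpha)$. For (L2), assume $y\notin\alpha$. The site $x$ has a corner $z\in\alpha\setminus\partial D$, since if it touches an endpoint of $\alpha$, the adjacent edge of $\alpha$ is one of its sides. If $z$ is adjacent to $y$, both sites along the edge $yz$ are in $\Near(\alpha)$, and we use this edge. If $z$ is opposite to $y$, then $x$ does not meet $\partial D$, and we go clockwise around $x$.

\begin{lemma}[Gluing]
\label{lem:gluing}
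Let $I,J,I',J'$ be disjoint arcs of $\partial D$ such that $I$ and $J$ separate $I'$ from $J'$. Then
\begin{equation}
\label{eq:gluing}
\Prob(I\to J')\ge\delta^2\,\Prob(I\to J)\,\Prob(I'\to J').
\end{equation}
Suppose further that the counterclockwise order is $I,J',J,I'$, and that $Z\subset D$ is a segment with an endpoint on the stretch from $I$ to $J'$. Then, for $d\ge2$, \eqref{eq:gluing} also holds when the two chords on the right are required to have distance at least $d$ from $Z$, and the chord on the left distance at least $d-1$.
\end{lemma}
\begin{proof}
By the Harris inequality, it suffices to compare $\Prob(I\to J')$ with the probability that both events on the right occur.

First let the counterclockwise order be $I,I',J,J'$, which is a left turn. Let $a\in I$ be the start of the first chord and $b\in J'$ the end of the second. The sites along the stretch from $b$ to $a$ are left of both chords. Those along the stretch from $a$ to $b$ are right of at least one. Lemma \ref{lem:envelope} gives a barrier chord from $a$ to $b$.

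Now let the order be $I,J',J,I'$, and condition on $\alpha^*=\alpha$. Suppose $\beta$ is a barrier chord from $I'$ to $J'$. Its first right-hand site is in $\Left(\alpha)$ and its last is in $\Right(\alpha)$. Let $g$ be the part of $\beta$ starting with the last edge whose right-hand site is not in $\Far(\alpha)$. That site is in $\Near(\alpha)$, by (L1) or because the edge is the last one of $\beta$. Thus the following event $F_\alpha$ occurs:
\begin{quote}
There is a path $g$ in $D$ which meets $\partial D$ only at its final vertex, in $J'$. Its first edge has its right-hand site in $\Near(\alpha)$, its other edges have theirs in $\Far(\alpha)$, and it has no defect in $\Far(\alpha)$.
\end{quote}
This event depends only on the thresholds in $\Far(\alpha)$. Reveal them, and on $F_\alpha$ choose $g$ and a link from $\alpha$ to its start by a fixed rule. Together, $g$ and the link have at most two right-hand sites in $\Near(\alpha)$. By Lemma \ref{lem:leftmost}, these have threshold $5$ with conditional probability at least $\delta^2$. In that case the union of $\alpha$, the link and $g$ has no defect, because all right-hand sites of $\alpha$ lie in $\Near(\alpha)$. Follow $\alpha$ to the link, then follow the link and $g$, and erase loops. The result is a barrier chord from $I$ to $J'$. Summing over $\alpha$ proves \eqref{eq:gluing}.

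For the last claim, a chord from $I$ to $J$ at distance at least $d$ from $Z$ has the open $d$-neighborhood of $Z$ in $D$ on its right. Then so does $\alpha^*$. Add to $F_\alpha$ the condition $\dist(g,Z)\ge d$, and note that links stay within distance $1$ of $\alpha$.
\end{proof}

Let $\rho(n)$ be the probability that a barrier chord of $[0,10n]\times[0,n]$ runs from the west side to the east side.

\begin{lemma}[Closing a circuit]
\label{lem:circuit}
For $n\ge3$, the box $B_n$ is contained in a finite stable set with probability at least $\delta^6\rho(n)^4$.
\end{lemma}
\begin{proof}
Let $D=[-5n,5n]^2$ and $Z=\{0\}\times[-5n,0]$. Consider four bands, crossed in the clockwise sense:
\begin{equation}
\label{eq:bands}
\begin{aligned}
&[-4n,-3n]\times[-5n,5n]\ \text{ northward}, &\qquad &[-5n,5n]\times[3n,4n]\ \text{ eastward},\\
&[3n,4n]\times[-5n,5n]\ \text{ southward}, & &[-5n,5n]\times[-4n,-3n]\ \text{ westward}.
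\end{aligned}
\end{equation}
Let $I$ and $J$ be the bottom sides of the first and third bands. Apply the last part of Lemma \ref{lem:gluing} twice to the first three bands. With probability at least $\delta^4\rho(n)^3$, some barrier chord from $I$ to $J$ has distance at least $3n-2$ from $Z$. By the Harris inequality, with probability at least $\delta^4\rho(n)^4$ the fourth band is also crossed by a barrier chord $\beta$. Condition on the leftmost chord $\alpha^*=\alpha$ from $I$ to $J$, where $\dist(\alpha,Z)\ge3n-2$.

The first and last right-hand sites of $\beta$ are in $\Left(\alpha)$, while the edges of $\beta$ that touch the vertical axis have theirs in $\Far(\alpha)$. So some maximal run $g$ of edges of $\beta$ with right-hand sites in $\Far(\alpha)$ starts east of the axis and ends west of it. By (L1), both ends of $g$ are corners of sites in $\Near(\alpha)$. The existence of such a barrier $g$ in the interior of the fourth band depends only on the thresholds in $\Far(\alpha)$. Choose one by a fixed rule, with a link from $z\in\alpha$ to its start and a link from its end to $z'\in\alpha$. With conditional probability at least $\delta^2$, the right-hand sites of the links have threshold $5$. Then $\alpha$, $g$ and the links together have no defect.

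We claim that $z'$ precedes $z$ on $\alpha$. Prolong $Z$ upward until it first meets $\alpha$, at a point $y$. This segment cuts the Jordan region to the right of $\alpha$ in two. The part on its west side is bounded by $\alpha$ before $y$, and the part on its east side by $\alpha$ after $y$. The walk from $z$ to $z'$ through $g$ stays in the closed region. It first reaches the segment from the east and last leaves it to the west. The claim follows.

Now follow $\alpha$ from $z'$ to $z$ and return through $g$. This closed walk has distance at least $3n-3$ from the origin. Its winding number about the origin is $-1$, since only $g$ meets the negative vertical axis. Decomposing the walk into circuits, we find a clockwise barrier around $B_n$. Its interior is stable.
\end{proof}

\begin{lemma}[Slanted and long-way crossings]
\label{lem:slanted}
Suppose $\rho(n)\to0$, and fix $\varepsilon\in(0,1)$. As $n\to\infty$, the following probabilities tend to $0$ uniformly over rectangles $[0,a]\times[0,b]$ with $\varepsilon n\le a,b\le n$:
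\begin{enumerate}
\item[(i)] that there is a barrier chord from bottom to top whose endpoints have horizontal separation at least $\varepsilon n$;
\item[(ii)] provided $b\ge a+\varepsilon n$, that there is any barrier chord from bottom to top.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be the probability in question, and put $\ell=\lfloor\varepsilon n/10\rfloor$. Write $j^-$ and $j^+$ for the arcs with abscissas $j\ell,\dots,(j+1)\ell-1$ at heights $0$ and $b$. For large $n$, each side meets at most $21/\varepsilon$ of these arcs. So there are $i,j$ such that a chord of the given kind runs from $i^-$ to $j^+$ with probability at least $P'=(\varepsilon/21)^2P$.

In case (i), $d=|j-i|\ge2$. Work in $D=[-20n,20n]\times[0,b]$. Translations, and reflections in horizontal or vertical lines followed by reversal, give
\[
\Prob\big(l^-\to(l+d)^+\big)\ge P',\qquad \Prob\big(l^+\to(l+d)^-\big)\ge P',\qquad 0\le l\ell\le12n .
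\]
For $l\ge2$, Lemma \ref{lem:gluing} joins $0^-\to l^\pm$ and $(l-1)^\pm\to(l-1+d)^\mp$ into $0^-\to(l-1+d)^\mp$. Start from $0^-\to d^+$. After at most $C/\varepsilon$ steps, the chord ends beyond abscissa $\ell+10b$, so it crosses $[\ell,\ell+10b]\times[0,b]$ from west to east. Hence $\rho(b)\ge(\delta^2P')^{C/\varepsilon}$, which proves (i).

In case (ii), work in the square $D=[0,b]^2$, omitting its corners from all arcs. It contains our rectangle, its translate by $(6\ell,0)$, and a rotated copy. So $i^-\to j^+$ and $(i+6)^-\to(j+6)^+$ each have probability at least $P'$, and $\text{west}\to\text{east}$ has probability at least $P$. Gluing the first of these events to the third gives $i^-\to\text{east}$. Gluing the result to the second gives
\[
\Prob\big(i^-\to(j+6)^+\big)\ge\delta^4P(P')^2.
\]
One of $|j-i|$ and $|j+6-i|$ is at least $3$, which forces a horizontal separation of at least $\varepsilon n/10$. Now apply (i) to $D$, with $\varepsilon/10$ in place of $\varepsilon$.
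\end{proof}

Let $\pi(s)$ be the probability that a barrier of diameter at least $s$ meets $[0,s]^2$. Such a barrier can be trimmed to diameter exactly $s$ while still meeting the square. So this event depends only on sites within distance $s+1$ of the square.

\begin{proposition}[Finite-size criterion]
\label{prop:criterion}
There is an absolute constant $\kappa>0$ such that, for every $H$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\theta(H)>0$;
\item[(ii)] $\rho(n)\to0$;
\item[(iii)] $\pi(s)<\kappa$ for some integer $s\ge2$;
\item[(iv)] for some $c,C>0$ and all $n$, the probability that a barrier of diameter at least $n$ passes through a given vertex is at most $Ce^{-cn}$.
\end{enumerate}
When they hold, with positive probability no barrier circuit surrounds the site $0$.
\end{proposition}
\begin{proof}
(i)$\Rightarrow$(ii). By ergodicity, almost surely some site belongs to no finite stable set. So the probability in Lemma \ref{lem:circuit} tends to $0$.

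(ii)$\Rightarrow$(iii). Set $M=10^5$ and $\varepsilon=1/(8M)$, and let $s$ be a large multiple of $8M$. For a square $Q$ of the grid of mesh $s$, consider the rectangles within distance $2s$ of $Q$ whose sides lie on the grid of mesh $\varepsilon s$ and have length at most $2s$. Call $Q$ \emph{exceptional} if one of them has a barrier chord between opposite sides which either has lateral displacement at least $s/10$, or crosses a non-square rectangle the long way. The number of rectangles does not depend on $s$. By Lemma \ref{lem:slanted}, the probability $e(s)$ that $Q$ is exceptional tends to $0$.

We claim that if $Q$ is not exceptional, then every barrier path $\gamma_1$ of diameter $s$ meeting $Q$ contains $M$ edge-disjoint subpaths of diameter at least $s/10$. Suppose that a subpath $\gamma_i$ has diameter $d_i\ge s/2$, attained, say, in the vertical direction. It meets two horizontal grid lines at distance $b\ge d_i-2\varepsilon s$. Let $\eta$ be a subpath joining these lines and otherwise lying strictly between them. Enclose $\eta$ between the nearest vertical grid lines that it does not meet, and let $a$ be their distance. Then $\eta$ is a chord of the resulting rectangle, so $a\ge b$. Thus $\eta$ has width at least $d_i-4\varepsilon s$. Let $\gamma_{i+1}$ be the part of $\eta$ between a leftmost and a rightmost vertex. The horizontal displacement of $\eta$ is less than $s/10$, so one of the two remaining pieces of $\eta$ has diameter at least
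\[
\tfrac12\left(d_i-4\varepsilon s-s/10\right)\ge s/10 .
\]
Set this piece aside and repeat with $\gamma_{i+1}$. Since $d_{i+1}\ge d_i-4\varepsilon s$, we can do so $M$ times, and the claim follows.

Let $s_j=100^js_0$. Call a square of the grid of mesh $s_j$ \emph{bad} if it meets a barrier path with diameter at least $s_j$ and at most $M^j$ edges. Let $p_j$ be the probability of this event, so that $p_0=0$. Suppose a square at scale $s_{j+1}$ is bad and not exceptional. By the claim, within distance $s_{j+1}$ of it there is a barrier with diameter at least $10s_j$ and at most $M^j$ edges. This barrier makes two squares at scale $s_j$ bad, at mutual distance at least $8s_j$. Such squares are bad independently, so
\[
p_{j+1}\le e(s_{j+1})+C_0\,p_j^2
\]
with an absolute constant $C_0$. Take $\kappa'<\min\{\kappa,1/(2C_0)\}$, and take $s_0$ so large that $e(s_j)\le\kappa'/2$ for all $j$. By induction, $p_j\le\kappa'$ for all $j$. On the other hand, a path of diameter $s_j$ has fewer than $(s_j+1)^2$ edges, which is less than $M^j$ for large $j$. For such $j$ we have $\pi(s_j)=p_j<\kappa$.

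(iii)$\Rightarrow$(iv). Mark the squares of the grid of mesh $s$ that meet a barrier of diameter at least $s$. The marks have a range of dependence bounded by an absolute constant. A barrier of diameter at least $n\ge s$ through a given vertex produces a path of at least $n/(2s)$ marked squares starting there. The Peierls bound gives (iv) if $\kappa$ is small enough.

(iv)$\Rightarrow$(i). A union bound gives
\begin{equation}
\label{eq:circuit_tail}
\Prob(\text{a barrier circuit of diameter at least $n$ surrounds the site }0)\le Ce^{-cn}.
\end{equation}
Fix $n$ for which this is less than $1$. Smaller barrier circuits around $0$ are impossible if $k=1$ on $B_n$. By the Harris inequality, with positive probability there is no barrier circuit around $0$. A component of a stable set is stable, so on this event $0$ belongs to no finite stable set.
\end{proof}

\section{Arrival-Time Estimates}

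The front leaves holes behind, so it is easier to record when it comes close to a site. For an integer $r\ge2$, define
\[
T_A(z)=\inf\{t:z\in(A_t)^{+r}\},\qquad \tau=(8r+1)^2 .
\]
A \emph{pocket} is a stable set of diameter less than $r$. Let $W$ be the union of all pockets. The next lemma shows that in the absence of large barriers, a head start of distance $r$ is worth at most $2\tau$ units of time, however far away the target is.

\begin{lemma}[Catching up]
\label{lem:catch}
Suppose that no barrier has diameter $r$ or more, and let $A$ be infinite and connected. Then
\begin{equation}
\label{eq:fill}
A^{+2r}\subset(A_\tau)^{+r},\qquad A^{+2r}\setminus W\subset A_\tau .
\end{equation}
Moreover, for every $A'\subset A^{+r}$ and every site $z$,
\begin{equation}
\label{eq:catch}
T_A(z)\le T_{A'}(z)+2\tau .
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in A^{+2r}$ and $Q=x+B_{4r}$. Run the dynamics from $A\cap Q$, ignoring all sites outside $Q$. It stops within $|Q|=\tau$ steps, at a subset of $A_\tau$. Let $V$ be a component of the final set containing a site of $A$ within distance $2r$ of $x$. Then $V$ reaches $\partial Q$, since $A$ is infinite and connected.

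If $x\in V$, we are done. Otherwise, let $S$ be the component of $x$ in $Q\setminus V$. By (D), the edges between $S$ and $V$ form a chord or a circuit. With $S$ on its right it is a barrier, so it has diameter less than $r$. It separates two sites of $x+B_{2r}$, and therefore cannot reach $\partial Q$. So it is a circuit with interior $S$. Hence $S$ is a pocket and $\dist(x,V)\le r$, which proves \eqref{eq:fill}.

Next we show by induction that $A'_t\setminus W\subset A_{\tau+t}$. By \eqref{eq:fill}, we have $(A')^{+r}\setminus W\subset A_\tau$, which covers $t=0$. Let $x\in A'_{t+1}$ have distance more than $r$ from $A'$. A pocket can contain an invaded site only if it meets $A'$, so
\begin{equation}
\label{eq:pockets}
A'_t\cap W\subset(A')^{+(r-1)} .
\end{equation}
Thus the neighbors of $x$ in $A'_t$ lie outside $W$, and by induction they belong to $A_{\tau+t}$. There are at least $k(x)$ of them, so $x\in A_{\tau+t+1}$.

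Together with \eqref{eq:pockets} and \eqref{eq:fill}, this shows $A'_t\subset(A_{\tau+t})^{+r}$. The set $A_{\tau+t}$ is again infinite and connected, so \eqref{eq:fill} gives $(A'_t)^{+r}\subset(A_{2\tau+t})^{+r}$. This is \eqref{eq:catch}.
\end{proof}

Fix a field with $\theta(H)>0$, a unit vector $u$, and an exponent $q\ge20$. Constants may depend on $\varphi$, $H$ and $q$, but not on $u$. For a large real $n$, put $r=\lceil K\log n\rceil$. Let $G$ be the event that no barrier of diameter at least $r$ meets $[-2n^7,2n^7]^2$. By Proposition \ref{prop:criterion}, we may choose $K$ so that $\Prob(G^c)\le n^{-q-5}$.

The \emph{truncated environment} is obtained by setting $k=1$ outside $B_{n^7}$. On $G$, it satisfies the hypothesis of Lemma \ref{lem:catch}. For any initial set, truncation does not affect the evolution in $B_{n^6}$ up to time $n^6$. So on $G$ we may use the lemma in this range, which covers all applications below.

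Write $\Pi_a=\{x:x\cdot u\le a\}$, an infinite connected set, and let $X(\ell)=T_{\Pi_{-\ell}}(0)$. This is non-decreasing in $\ell$. Since the front moves by nearest-neighbor steps, $X(n)\ge n-2r$. Iterating \eqref{eq:fill} shows that on $G$,
\[
X(n)\le t_*:=\lceil n/r\rceil\tau\le Cn\log n .
\]
Define $\mu_n=\E[X(n)\wedge t_*]$.

\begin{proposition}[Concentration of arrival times]
\label{prop:concentration}
There is $C$ such that, with $\Delta_n=C\sqrt n\log^3n$, for all large $n$,
\[
\Prob(|X(n)-\mu_n|>\Delta_n)\le n^{-q}.
\]
\end{proposition}
\begin{proof}
Work in the truncated environment, with $A=\Pi_{-n}$ and $T=X(n)\wedge t_*$. Let $\bar A_t$ consist of $A_t$ and its neighbors. Let $\F_t$ be generated by $A_0,\dots,A_t$ and the thresholds in $\bar A_t$, and let $\F_{-1}$ be trivial. Then $A_t$ is $\F_{t-1}$-measurable. Given $\F_t$, the thresholds outside $\bar A_t$ have their original law.

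Approximate $T$ by giving the front a head start at time $t$:
\[
Y_t=t\wedge T+\mathbf 1_{\{T>t\}}\big(T_{\bar A_t}(0)\wedge t_*\big).
\]
We always have $|T-Y_t|\le t_*$. On $G$, monotonicity and \eqref{eq:catch} give $0\le T-Y_t\le2\tau$. The time $T_{\bar A_t}(0)$ does not depend on the thresholds in $\bar A_t$. So $\E[Y_t\mid\F_t]$ is a function of $A_0,\dots,A_t$, and therefore equals $\E[Y_t\mid\F_{t-1}]$. With the notation $\partial_t\xi=\E[\xi\mid\F_t]-\E[\xi\mid\F_{t-1}]$, it follows that
\[
T-\mu_n=\sum_{t=0}^{t_*}\partial_tT=\sum_{t=0}^{t_*}\partial_t\big[(T-Y_t)\mathbf 1_G\big]+\sum_{t=0}^{t_*}\partial_t\big[(T-Y_t)\mathbf 1_{G^c}\big].
\]
The terms of the first sum on the right are martingale differences bounded by $2\tau$. By Azuma's inequality, its absolute value exceeds $C\tau\sqrt{t_*\log n}$ with probability at most $n^{-q-1}$. The second sum has $L^1$ norm at most $2t_*(t_*+1)\Prob(G^c)\le n^{-q-1}$. Since $T=X(n)$ on $G$, the result follows.
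\end{proof}

\section{Proof of Theorem \ref{thm:main}}

To obtain the speed, we must show that $\mu_n/n$ converges. The radius $r$ changes with $n$, so we compare different scales through the time $\sigma(\ell)$ at which $0$ is actually invaded from $\Pi_{-\ell}$. On $G$, for $n\le\ell\le n^4$,
\begin{equation}
\label{eq:true_time}
\sigma(\ell)=\infty\ \text{ if }0\in W,\qquad X(\ell)\le\sigma(\ell)\le X(\ell)+\tau<\infty\ \text{ if }0\notin W .
\end{equation}
The first case holds because a pocket containing $0$ is disjoint from $\Pi_{-\ell}$. The second follows from \eqref{eq:fill}.

\begin{lemma}[Existence of the speed]
\label{lem:speed}
If $\theta(H)>0$, there is $v(u)\in(0,1]$ such that $|\mu_n-n/v(u)|\le C\Delta_n$ for all large $n$.
\end{lemma}
\begin{proof}
Keep $n$, and hence $r$, fixed for now. We claim that for $\ell\ge0$ and integers $0\le s,t\le n^5$,
\begin{align}
\Prob(X(\ell+n)\le s+t)&\le\Prob(X(\ell)\le t)+|B_{t+r}|\,\Prob(X(n)\le s),\label{eq:lower}\\
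\Prob(X(\ell+n)>s+t+2\tau)&\le\Prob(X(\ell)>t)+|B_{t+r}|\,\Prob(X(n)>s)+\Prob(G^c).\label{eq:upper}
\end{align}
Let $A=\Pi_{-\ell-n}$. The time $T_A(z)$ has the law of $X(\ell+n+z\cdot u)$. So it is stochastically at least $X(n)$ for $z\notin\Pi_{-\ell}$, and at most $X(n)$ for $z\in\Pi_{-\ell}$. Also, the event $\{T_{A'}(0)\le t\}$ depends on $A'$ only through $A'\cap B_{t+r}$.

If $T_A(z)>s$ for all $z\in B_{t+r}\setminus\Pi_{-\ell}$, then $A_s\cap B_{t+r}\subset\Pi_{-\ell}$. In that case $X(\ell+n)\le s+t$ implies $X(\ell)\le t$, which proves \eqref{eq:lower}. If $T_A(z)\le s$ for all $z$ in $A'=B_{t+r}\cap\Pi_{-\ell}$, then $A'\subset(A_s)^{+r}$. Applying \eqref{eq:catch} to $A_s$ and $A'$ proves \eqref{eq:upper}.

Iterate these inequalities, starting from Proposition \ref{prop:concentration}. For each integer $1\le j\le n^3+1$, we obtain
\[
\Prob\big(|X(jn)-j\mu_n|>j(\Delta_n+2\tau)\big)\le Cn^{13-q}.
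\]
Let $n'\in[n^2,n^4]$. Use this bound with $j=\lfloor n'/n\rfloor$ and $j+1$, together with monotonicity, \eqref{eq:true_time} and $\mu_n\le Cn\log n$. Outside an event whose probability tends to $0$, if $0$ belongs to no finite stable set, then
\[
\Big|\frac{\sigma(n')}{n'}-\frac{\mu_n}{n}\Big|\le\frac{C\Delta_n}{n}.
\]
In the same sense, Proposition \ref{prop:concentration} and \eqref{eq:true_time} at scale $n'$ give $|\sigma(n')-\mu_{n'}|\le2\Delta_{n'}$. As $\theta(H)>0$, both estimates hold at once with positive probability when $n$ is large. Hence
\[
\Big|\frac{\mu_{n'}}{n'}-\frac{\mu_n}{n}\Big|\le\frac{C\Delta_n}{n},\qquad n^2\le n'\le n^4 .
\]
Summing along the scales $n,n^2,n^4,\dots$ extends this to all $n'\ge n^2$, with a larger $C$. So $\mu_n/n$ converges to a finite limit at the stated rate. The limit is at least $1$, because $\mu_n\ge n-2r$. We define $v(u)$ to be its reciprocal.
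\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $m=\theta$. For fixed $s$, the probability $\pi(s)$ involves finitely many thresholds and is therefore continuous in $H$. By Proposition \ref{prop:criterion}, the set $\{H:\theta(H)>0\}$ is open. Since $\theta$ is non-decreasing, this set is $(H_c,\infty)$. In particular, $\theta(H_c)=0$.

Each $\theta_n$ is continuous, so $\limsup_{H\downarrow H_c}\theta(H)\le\inf_n\theta_n(H_c)=0$. Thus $\theta$ is continuous at $H_c$. The difference $\theta_n-\theta$ is at most the probability in \eqref{eq:circuit_tail}, which is non-increasing in $H$. So $\theta_n\to\theta$ uniformly on $[H_0,\infty)$ for every $H_0>H_c$, and $\theta$ is continuous on $\R$.

Next, consider finite initial sets. If the set invaded from $\{0\}$ is finite, its outer boundary is a barrier circuit. So for $H>H_c$ it is infinite with positive probability, by the last claim of Proposition \ref{prop:criterion}. For $H\le H_c$, the same proposition gives $\limsup\rho(n)>0$. With probability at least $\rho(n)^4$, the four bands \eqref{eq:bands} are all crossed by barrier chords in the counterclockwise sense. These events are independent along a sparse sequence of scales, so almost surely infinitely many of them occur. When one does, let $V$ be the set of sites of $[-5n,5n]^2$ to the left of all four chords. Then $B_n\subset V\subset B_{4n}$. Any site $x\notin V$ adjacent to $V$ lies to the right of one of the chords, so it has fewer than $k(x)$ neighbors in $V$. Hence an invasion from $A\subset B_n$ never leaves $V$. This proves (a).

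By monotonicity, $\Prob(x\in A_\infty)\le\theta_{\dist(x,A)}$. So (b) follows from Proposition \ref{prop:pinning}. The same inequality shows that the upper limit in \eqref{eq:m} is at most $\theta(H)$, which proves \eqref{eq:m} for $H\le H_c$.

Finally, let $H>H_c$ and $n=x\cdot u$, so that $\sigma_u(x)$ has the law of $\sigma(n)$. By \eqref{eq:true_time},
\[
\Prob(\sigma(n)<\infty)\ge\Prob(0\notin W)-\Prob(G^c)\ge\theta(H)-n^{-q},
\]
which completes the proof of \eqref{eq:m}. Combining \eqref{eq:true_time}, Proposition \ref{prop:concentration} and Lemma \ref{lem:speed} with $q=\max\{p,20\}$ gives \eqref{eq:speed} for large $n$, and enlarging $C$ covers the remaining values. The speed does not depend on $p$, because $\sigma(n)/n$ converges in probability to $1/v(u)$ conditionally on being finite.
\end{proof}

\end{document}
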